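\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\SOP}{\mathrm{SOP}}
\newcommand{\NSOP}{\mathrm{NSOP}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\NTP}{\mathrm{NTP}}
\newcommand{\ATP}{\mathrm{ATP}}
\newcommand{\NATP}{\mathrm{NATP}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{$\SOP_2=\SOP_n\neq\SOP$ in $\NTP_2$ theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

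\begin{abstract}
A theory with $\SOP_2$ has $\SOP_n$ for every $n$, unless it has the antichain tree property. Hence the $\SOP_n$ hierarchy collapses in $\NTP_2$ theories, which answers a question of Chernikov from 2014. The collapse does not reach the strict order property: we construct a non-simple $\NTP_2$ theory without $\SOP$.
\end{abstract}
\maketitle

\section{Introduction}

Between the strict order property $\SOP$ and the tree property $\TP$ lie the properties $\SOP_n$, defined by Shelah for $n\geq3$ \cite{Sh96} and by D\v{z}amonja and Shelah for $n=1,2$ \cite{DS}. They form a chain
\[
\SOP\Longrightarrow\cdots\Longrightarrow\SOP_4\Longrightarrow\SOP_3\Longrightarrow\SOP_2\Longrightarrow\SOP_1\Longrightarrow\TP .
\]
Its lower end was recently determined. Mutchnik proved $\SOP_1=\SOP_2$ \cite{Mut}, and Chernikov proved the following.

\begin{fact}[\cite{Che26}]\label{fact:che}
Every theory with $\SOP_2$ has $\SOP_3$.
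\end{fact}

Examples in \cite{Sh96} show that this does not continue to $\SOP_4$ in general. Those examples have $\TP_2$, and Chernikov asked whether the hierarchy collapses in $\NTP_2$ theories \cite[Problem 3.16]{Che14}. The strongest form of the question is whether every $\NTP_2$ theory without $\SOP$ is simple. A counterexample to this is asserted in \cite{Sh90}, but the question has been treated as open; see the introductions of \cite{Mut26,Bai}.

Conant showed that $\NTP_2$ free amalgamation theories are simple \cite{Con}. Mutchnik derived the collapse from an unproved hypothesis about the real-valued $\NSOP_r$ hierarchy \cite{Mut26}. Bailetti conjectured that every $\NSOP$ theory with $\SOP_3$ has $\mathrm{PM}^{(2)}$, a strengthening of $\TP_2$. He proved this for a class of free amalgamation theories and, under Mutchnik's hypothesis, for $\NSOP_n$ theories \cite{Bai}.

We settle both forms of the question. The first theorem only needs to exclude the antichain tree property $\ATP$ of Ahn and Kim \cite{AK}, which implies $\TP_2$.

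\begin{theorem}\label{thm:main}
If $T$ has $\SOP_2$, then $T$ has $\SOP_n$ for every $n\geq3$, or $T$ has $\ATP$. In particular, an $\NTP_2$ theory which is $\NSOP_n$ for some $n$ is simple.
\end{theorem}

\begin{theorem}\label{thm:example}
There is a countable complete theory which is $\NTP_2$, has $\SOP_n$ for every $n$, and does not have $\SOP$.
\end{theorem}

So Theorem~\ref{thm:main} cannot be improved to give $\SOP$, and Bailetti's conjecture is false. For finitely homogeneous structures the improvement does hold.

\begin{theorem}\label{thm:fh}
If $T$ eliminates quantifiers in a finite relational language and has $\SOP_2$, then $T$ has $\SOP$ or $\ATP$.
\end{theorem}

We do not decide whether $\ATP$ can be replaced by $\mathrm{PM}^{(2)}$ in Theorem~\ref{thm:main}.

The proof of Theorem~\ref{thm:main} starts from Fact~\ref{fact:che} and climbs one step at a time. If $T$ has $\SOP_m$ and is $\NSOP_{m+1}$, certain pairs of formulas can be made to alternate along an indiscernible sequence. Without $\ATP$, alternating formulas can be interleaved arbitrarily, and this lets us build an antichain tree after all. The theory in Theorem~\ref{thm:example} describes a random linear order through finite approximations to its probabilities.

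\subsection*{AI disclosure} The proofs and the text of this paper were produced by an AI model.

\section{Preliminaries}

We work in a monster model $\mathbb M$ of a complete theory $T$. Variables may be finite tuples.

\subsection{Trees}
For $\eta,\nu\in2^{<\omega}$, we write $\eta\triangleleft\nu$ if $\eta$ is a proper initial segment of $\nu$. An \emph{antichain} is a set of pairwise incomparable nodes.

\begin{defn}
Let $\varphi(x;y)$ be a formula.
\begin{enumerate}
\item It has $\SOP_2$ if there are $(b_\eta)_{\eta\in2^{<\omega}}$ such that the formulas $\varphi(x;b_\eta)$ are consistent along every branch, and any two at incomparable nodes are inconsistent.
\item It has $\ATP$ if there are $(b_\eta)_{\eta\in2^{<\omega}}$ such that the formulas $\varphi(x;b_\eta)$ are consistent along every antichain, and any two at nodes $\eta\triangleleft\nu$ are inconsistent.
\item It has $\TP_2$ if there are $(b_{i,j})_{i,j<\omega}$ such that $\{\varphi(x;b_{i,f(i)}):i<\omega\}$ is consistent for every $f\in\omega^\omega$, and $\varphi(x;b_{i,j})\wedge\varphi(x;b_{i,j'})$ is inconsistent for $j\neq j'$.
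\end{enumerate}
A theory has one of these properties if some formula does.
\end{defn}

Taking $b_{i,j}:=b_{0^i10^j}$ shows that $\ATP$ implies $\TP_2$.

\begin{fact}[{\cite[Theorem III.7.11]{Sh90}, \cite{KK}}]\label{fact:dichotomy}
A theory is not simple if and only if it has $\SOP_2$ or $\TP_2$.
\end{fact}

\subsection{\texorpdfstring{$\SOP_n$ and $\SOP$}{SOPn and SOP}}
For $n\geq3$, a formula $R(x,x')$ has $\SOP_n$ if there are $(a_i)_{i<\omega}$ with $\models R(a_i,a_j)$ for all $i<j$, while $\bigwedge_{r\in\mathbb Z/n}R(x_r,x_{r+1})$ is inconsistent. A formula $\varphi(x;y)$ has $\SOP$ if there is an infinite strictly increasing chain of sets $\varphi(\mathbb M;b_i)$.

The next lemma is a known reformulation of $\NSOP_n$; compare the helix maps of \cite{Mut26} and \cite[Lemma 2.3]{Che26}.

\begin{lemma}\label{lem:cycle}
Let $T$ be $\NSOP_n$, $n\geq3$, and let $p_r(w_r,w_{r+1})$, $r\in\mathbb Z/n$, be partial types. Suppose that for every $L<\omega$ there are $(c^i_r)_{i<L,\,r\in\mathbb Z/n}$ with $\models p_r(c^i_r,c^j_{r+1})$ for all $r$ and all $i<j$. Then $\bigcup_rp_r(w_r,w_{r+1})$ is consistent.
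\end{lemma}

\begin{proof}
By compactness we may assume that the $p_r$ are formulas. The relation $\bigwedge_rp_r(w_r,w'_{r+1})$ between $\bar w$ and $\bar w'$ has an infinite chain, so it has an $n$-cycle $(\bar d^{\,r})_{r\in\mathbb Z/n}$. The tuple $(d^r_r)_r$ is a solution.
\end{proof}

\subsection{Repeatable formulas}
Fix an indiscernible sequence $(z_t)_{t\in\Q}$. For finite $A\subseteq\Q$, let $z_A$ list $(z_t)_{t\in A}$ in increasing order, and write $\varphi(v;A)$ for $\varphi(v;z_A)$. We call $|A|$ the \emph{arity} of $\varphi$. A conjunction of such formulas is regarded as a single formula on the union of their index sets. We write $A<B$ if every element of $A$ is below every element of $B$.

\begin{defn}
A set $\Phi$ of formulas is \emph{repeatable} if $\bigwedge_{i\leq s}\varphi_i(v;A_i)$ is consistent whenever $\varphi_1,\dots,\varphi_s\in\Phi$ (with repetitions allowed) and $A_1<\dots<A_s$ have the appropriate sizes. A formula $\varphi$ is repeatable if $\{\varphi\}$ is.
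\end{defn}

By indiscernibility, this consistency does not depend on the choice of $A_1<\dots<A_s$. It follows that a repeatable set stays repeatable when we add a conjunction of its members on consecutive sets. It also stays repeatable when we add a formula $\chi$ such that some member $\varphi(v;A)$ implies $\chi(v;A')$ for some $A'\subseteq A$.

\subsection{Random orders}
A \emph{random order} on a finite set is a probability distribution on its linear orders. A random order $\mu$ on an arbitrary set is a compatible family of random orders on its finite subsets. For a tuple $\bar x$ of $k$ distinct elements, $\mu_{\bar x}$ is the induced random order on $\{1,\dots,k\}$. We write $\|\mu-\nu\|$ for total variation distance. It is at most $1$, is convex, and does not increase under restriction.

\begin{lemma}\label{lem:random}
\begin{enumerate}
\item Random orders on $A$ and $B$ which agree on $A\cap B$ have a common extension to $A\cup B$.
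\item Let $Y\subseteq X$ be finite, let $\nu$ be a random order on $X$ with restriction $\kappa$ to $Y$, and let $\kappa'$ be a random order on $Y$. Then $\kappa'$ extends to some $\nu'$ on $X$ with $\|\nu-\nu'\|\leq\|\kappa-\kappa'\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), by compactness assume that $A,B$ are finite. Sample the order on $A\cap B$, sample its extensions to $A$ and to $B$ conditionally, and merge the two. For (2), keep the conditional distribution of the order on $X$ given the order on $Y$, choosing it arbitrarily where it is undefined.
\end{proof}

\section{\texorpdfstring{The implication $\SOP_m\Rightarrow\SOP_{m+1}$ in $\NATP$ theories}{The implication SOPm implies SOPm+1 in NATP theories}}

The first lemma applies to any indiscernible sequence $(z_t)_{t\in\Q}$.

\begin{lemma}\label{lem:interleave}
Assume that $T$ is $\NATP$ and $\{\varphi,\chi\}$ is repeatable. Then $\varphi(v;A)\wedge\chi(v;A')$ is repeatable, hence consistent, for all disjoint $A,A'$ of the appropriate sizes.
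\end{lemma}

\begin{proof}
The \emph{blocks} of $(A,A')$ are the maximal intervals of $A\cup A'$ contained in one of the two sets. We use induction on their number, for all $\varphi,\chi$ at once. The case of two blocks is immediate. Assume the lemma for at most $b$ blocks, where $b\geq2$, and let $(A,A')$ have blocks $E_0<\dots<E_b$. By symmetry assume $E_b\subseteq A$. Suppose that $N$ consecutive copies of $\varphi(v;A)\wedge\chi(v;A')$ are inconsistent.

Fix bounded open intervals $Z_0<\dots<Z_{b-3}<Z^{\gen{}}$ (only the last one if $b=2$). We choose sets $E^\eta_j$ of size $|E_j|$, for $\eta\in2^{<\omega}$ and $j\leq b$. For $j\leq b-3$, place them in $Z_j$ so that $E_j^\nu<E^\eta_j$ whenever $\eta<_{\rm lex}\nu$. Choose the other three recursively inside $Z^\eta$, together with open subintervals $Z^{\eta0},Z^{\eta1}$, so that
\[
E^\eta_{b-2}<Z^{\eta0}<Z^{\eta1}<E^\eta_b<E^\eta_{b-1}.
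\]
Let $A_\eta$ be the union of the $E^\eta_j$ with $j\equiv b\pmod 2$, and $A'_\eta$ the union of the others. If $\eta\triangleleft\nu$, then $(A_\eta,A'_\nu)$ is ordered like $(A,A')$.

We claim that for every finite antichain $\eta_1<_{\rm lex}\dots<_{\rm lex}\eta_s$, the formula
\[
\varphi(v;A_{\eta_1})\wedge\chi(v;A'_{\eta_1})\wedge\dots\wedge\varphi(v;A_{\eta_s})\wedge\chi(v;A'_{\eta_s})
\]
is repeatable. Add the conjuncts one at a time, from left to right. Let $\theta(v;W)$ be the conjunction so far. It forms a repeatable pair with the next conjunct: at the first step by hypothesis, and later because $\theta$ is repeatable and has both $\varphi$ and $\chi$ among its conjuncts. So it is enough to check that $W$ and the next index set form at most $b$ blocks.
\begin{itemize}
\item When we add $A_\eta$, both $E^\eta_{b-2}$ and $E^\eta_b$ lie above $W$. Hence $A_\eta$ contributes at most $\lfloor b/2\rfloor$ blocks, including the last one. The total is at most $b$.
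\item When we add $A'_\eta$, it contributes at most $\lceil b/2\rceil$ blocks, including the last one. If $b$ is odd it also contributes the first one, as $E_0^\eta<W$. Again the total is at most $b$.
\end{itemize}
This proves the claim.

Now take $N$ consecutive translates of the whole configuration. Let $\Psi_\eta(v)$ be the conjunction of $\varphi(v;A_\eta)\wedge\chi(v;A'_\eta)$ over these translates. The $\Psi_\eta$ are instances of one formula. They are consistent along antichains by the claim. If $\eta\triangleleft\nu$, then $\Psi_\eta\wedge\Psi_\nu$ is inconsistent by the choice of $N$. So $T$ has $\ATP$, a contradiction.
\end{proof}

For the rest of this section and the next, fix a formula $R(x,x')$ and an indiscernible sequence $(a_q)_{q\in\Q}$ with $\models R(a_q,a_{q'})$ for $q<q'$. Fix an increasing map $q$ from $\Q$ to the negative rationals, and put
\[
x_t:=a_{q(t)},\qquad y_t:=a_{-q(t)},\qquad z_t:=(x_t,y_t).
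\]
For $s<t$, the elements $x_s,x_t,y_t,y_s$ occur in this order in $(a_q)$. Thus $(z_t)_{t\in\Q}$ is indiscernible, and repeatability will refer to this sequence.

Below, $U$ is a finite tuple of variables, each of the sort of $x$. For a formula $S(u,v)$ we write $S(U,v)$ for $\bigwedge_{u\in U}S(u,v)$. Put $\delta(U;z):=R(U,y)$, where $z=(x,y)$. Call $\psi(U;\bar z)$ \emph{bounded} if $\{\psi,\delta\}$ is repeatable in the variable $U$. For example, $\alpha_0(u;z):=R(x,u)$ is bounded: take $u=x_t$ with $t$ large.

\begin{lemma}\label{lem:step}
Let $\psi$ be bounded, and let $A_1<\dots<A_s<D$ be finite. There is $U$ with $\models\psi(U;A_i)$ for all $i$ and $\models R(U,x_t)$ for all $t\in D$.
\end{lemma}

\begin{proof}
Boundedness gives such a $U$ with $y_t$ in place of $x_t$. The elements $x_t,y_t$ for $t\in D$ all lie in the same cut of $(a_q)$ over $z_{A_1},\dots,z_{A_s}$. So an automorphism fixing these tuples maps $\{y_t:t\in D\}$ onto $\{x_t:t\in D\}$.
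\end{proof}

\begin{prop}\label{prop:tree}
Fix a formula $S(u,v)$, and for bounded $\psi$ put
\[
\sigma_\psi(v;\bar z):=\exists U\bigl(\psi(U;\bar z)\wedge S(U,v)\bigr).
\]
Let $\alpha(U;\bar z)$ be bounded and let $\gamma(v;\bar z)$ have the same arity $K$. Suppose that $\sigma_\alpha(v;\bar z)\wedge\gamma(v;\bar z)$ is inconsistent, and that $\{\sigma_\psi,\gamma\}$ is repeatable for every bounded $\psi$. Then $T$ has $\ATP$.
\end{prop}

\begin{proof}
Assume that $T$ is $\NATP$. We show the following by induction on $h\geq1$. For all $K$-element sets $C_1<\dots<C_s$ and all (possibly empty) antichains $Y_1,\dots,Y_s\subseteq2^{<h}$, there are $(U_\eta,v_\eta)_{\eta\in2^{<h}}$ such that:
\begin{enumerate}
\item $\models S(U_\nu,v_\eta)$ whenever $\eta\triangleleft\nu$;
\item $\models\alpha(U_\eta;C_i)\wedge\gamma(v_\eta;C_i)$ whenever $\eta\in Y_i$;
\item $\models\delta(U_\eta;z_t)$ for all $\eta$, whenever $Y_i=\emptyset$ and $t\in C_i$.
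\end{enumerate}
For $h=1$, use that $\alpha$ is bounded and $\gamma$ is repeatable.

Suppose that the antichains $Y_i$ lie in $2^{<h+1}$. Let $I$ be the set of $i$ with $Y_i=\{\gen{}\}$, and let $J$ be its complement. Adding more sets $C_i$, we may assume that both are nonempty. For $i\in J$ and $e<2$, put $Y_i^e:=\{\eta:e^\frown\eta\in Y_i\}$. Let $C:=\bigcup_{i\in J}C_i$ and $\bar U:=(U_\eta)_{\eta\neq\gen{}}$. Let $\psi(\bar U;C)$ say that there exist $(v_\eta)_{\eta\neq\gen{}}$ such that, for both $e$, the family $(U_{e^\frown\eta},v_{e^\frown\eta})_{\eta\in2^{<h}}$ satisfies (1)--(3) for $(C_i,Y_i^e)_{i\in J}$.

The formula $\psi$ is bounded. Indeed, take any instances of $\psi$ and $\delta$ on consecutive sets. Enlarge the index of each instance of $\delta$ to a $K$-element set and give it the empty antichain. Then apply the inductive hypothesis to the whole resulting sequence, once for each $e$.

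Hence $\sigma_\psi$ and $\bigwedge_{i\in I}\gamma(v;C_i)$ form a repeatable pair. By Lemma~\ref{lem:interleave} there is $v_{\gen{}}$ with
\[
\models\sigma_\psi(v_{\gen{}};C)\wedge\bigwedge_{i\in I}\gamma(v_{\gen{}};C_i).
\]
The witnesses for $\sigma_\psi$ and $\psi$ provide $(U_\eta,v_\eta)$ for all $\eta\neq\gen{}$, with $\models S(U_\eta,v_{\gen{}})$. Finally, as $\alpha$ is bounded, there is $U_{\gen{}}$ satisfying its parts of (2) and (3). This completes the induction.

Now let $Y_1,\dots,Y_s$ list all antichains of $2^{<h}$. By (2), the formulas $\alpha(U_\eta;\bar z)\wedge\gamma(v_\eta;\bar z)$, in the variable $\bar z$, are consistent along antichains. By (1), those at $\eta\triangleleft\nu$ together imply $\sigma_\alpha(v_\eta;\bar z)\wedge\gamma(v_\eta;\bar z)$, which is inconsistent. Compactness gives $\ATP$.
\end{proof}

\begin{theorem}\label{thm:step}
If $m\geq3$ and $T$ has $\SOP_m$, then $T$ has $\SOP_{m+1}$ or $\ATP$.
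\end{theorem}

\begin{proof}
Let $R$ witness $\SOP_m$, and assume that $T$ is $\NSOP_{m+1}$. Let $S(u,v)$ say that there is an $R$-path of length $m-2$ from $u$ to $v$, and put $\gamma(v;z):=R(v,x)$. A solution of $\sigma_{\alpha_0}\wedge\gamma$ would give an $m$-cycle. By Proposition~\ref{prop:tree}, it remains to show that $\{\sigma_\psi,\gamma\}$ is repeatable for every bounded $\psi$. Let $k$ be the arity of $\psi$.

Call a tuple \emph{increasing} if it has the same type as $z_A$ for some $A$. For $w$ of length $n(k+1)$, let $\pi_n(v;w)$ be the conjunction of $\sigma_\psi,\gamma,\dots,\sigma_\psi,\gamma$ on consecutive pieces of $w$. It suffices to prove the following for every $n$.
\begin{itemize}
\item[$(*_n)$] For all finite $E<D$ there is $w$ such that $(w,z_D)$ is increasing and $\models\pi_n(x_e;w)$ for all $e\in E$.
\end{itemize}
This is trivial for $n=0$. Assume $(*_n)$, and let $E<D$ be given, with $E\neq\emptyset$. Choose $t$ with $E<t<D$, and put $D':=\{t\}\cup D$. Consider the following conditions on the cyclic list of $m+1$ tuples $V,(w,w'),X,U,u_1,\dots,u_{m-3}$.
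\begin{enumerate}
\item $(V,w')\equiv(x_E,z_{D'})$, and $\pi_n(v;w)$ for all $v\in V$.
\item $(w,X,w')$ is increasing, where $X$ has length $k$.
\item $\psi(U;X)$.
\item For any two consecutive terms of $U,u_1,\dots,u_{m-3},V$, the relation $R$ holds from every entry of the first to every entry of the second.
\end{enumerate}

We check the hypothesis of Lemma~\ref{lem:cycle}. Given $L$, choose disjoint sets $E_i,A_i,F_i$ of sizes $|E|,k,m-3$ for $i<L$, whose unions $G_i$ satisfy $G_0<\dots<G_{L-1}<D'$. Put
\[
V^i:=x_{E_i},\qquad X^i:=z_{A_i},\qquad (u^i_1,\dots,u^i_{m-3}):=x_{F_i},\qquad w'^{\,i}:=z_{D'}.
\]
Let $w^i$ be given by $(*_n)$ for the sets $\bigcup_{j<i}E_j$ and $\bigcup_{j>i}A_j\cup D'$. By Lemma~\ref{lem:step}, choose $U^i$ satisfying $\psi(U^i;A_j)$ for $j<i$ and $R(U^i,x_s)$ for $s\in\bigcup_{j>i}G_j$. Then each condition holds between a tuple with superscript $i$ and the next tuple of the cycle with any superscript $j>i$.

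So (1)--(4) have a common solution. After applying an automorphism, $V=x_E$ and $w'=z_{D'}$. For every $e\in E$ we have $\pi_n(x_e;w)$ by (1), $\sigma_\psi(x_e;X)$ by (3) and (4), and $\gamma(x_e;z_t)$ since $e<t$. Together with (2), this shows that $(w,X,z_t)$ witnesses $(*_{n+1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Fact~\ref{fact:che}, and then Theorem~\ref{thm:step} repeatedly. For the second statement, a non-simple $\NTP_2$ theory is $\NATP$, and it has $\SOP_2$ by Fact~\ref{fact:dichotomy}.
\end{proof}

\section{\texorpdfstring{The implication $\SOP_2\Rightarrow\SOP$ in finitely homogeneous $\NATP$ theories}{The finitely homogeneous case}}

\begin{proof}[Proof of Theorem~\ref{thm:fh}]
By Fact~\ref{fact:che}, let $R$ witness $\SOP_3$. Assume that $T$ is $\NSOP$. We verify the hypotheses of Proposition~\ref{prop:tree} with $S:=R$.

A \emph{limit type} is the type of a pair $(v,(c_i)_{i<\omega})$, where $(c_i)_{i<\omega}\equiv(z_i)_{i<\omega}$ and $(c_i)$ is indiscernible over $v$. If all relation symbols have arity at most $d$, a limit type is determined by its restriction to $v,c_0,\dots,c_{d-1}$. So there are finitely many limit types.

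For each limit type that contains $\neg\sigma_\psi$ for some bounded $\psi$, choose one such $\psi$. Let $\alpha$ be the conjunction of $\alpha_0$ and the chosen formulas, written with disjoint tuples $U$ and padded to a common arity $K$. Then $\alpha$ is bounded, and a limit type containing $\sigma_\alpha$ contains $\sigma_\psi$ for every bounded $\psi$. Put $\gamma:=\neg\sigma_\alpha$.

Fix a bounded $\psi$. By Ramsey's theorem and compactness there is $L\geq K$ such that, for every $v$ and every $L$-element $C\subseteq\Q$, one of $\gamma$ and $\sigma_\psi$ holds of $v$ on some subset of $C$. Let $\theta(v;C)$ say that $\gamma$ holds on some subset of $C$. Then it is enough to show that $\{\theta,\neg\theta\}$ is repeatable.

If $C<t$, then $\neg\theta(x_t;C)$ holds by Lemma~\ref{lem:step}. If $t<C$, then $\theta(x_t;C)$ holds, as $R$ has no $3$-cycles. So every pattern $\neg\theta,\dots,\neg\theta,\theta,\dots,\theta$ on consecutive sets is consistent. We finish with Shelah's argument from \cite[Theorem II.4.7]{Sh90}. If some pattern is inconsistent, then some consistent pattern becomes inconsistent when an adjacent pair $\neg\theta,\theta$ is exchanged. Let $\chi(v)$ be the conjunction at the other positions. As $C$ runs through consecutive sets in the gap left by this pair, the sets defined by $\chi(v)\wedge\theta(v;C)$ increase strictly. This contradicts $\NSOP$.
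\end{proof}

\section{\texorpdfstring{A non-simple $\NTP_2$ theory without $\SOP$}{A non-simple NTP2 theory without SOP}}

Random linear orders are the subject of the randomization of $(\Q,<)$ \cite{BYK}, a continuous theory which is NIP \cite{BY}. We make them first-order by labelling tuples with approximations to their distributions. The labels are chosen generically, in the spirit of \cite{CP}. The difficulty is that the existence of an element with prescribed labels is a closed condition on the other elements, but not an open one. To repair this, each element is allowed slightly larger errors with respect to a few others, its parents.

\subsection{The class $\K$}
Put $\eps_2:=1/100$, and for $N\geq2$ let
\[
\beta_N:=\eps_N/8,\qquad \eps_{N+1}:=\beta_N^N/6,\qquad \rho_N:=3\eps_{N+1}=\beta_N^N/2 .
\]
Note that $\sum_{j\geq N}\eps_j\leq2\eps_N$. For $m\geq2$ and $1\leq k\leq m$, fix a finite $\eps_m$-dense set $D_{m,k}$ of random orders on $\{1,\dots,k\}$. For each $m\geq2$, the language has the following symbols \emph{of level $m$}: unary functions $f_{m,1},\dots,f_{m,m}$, and a $k$-ary relation ``$\ell_m(\bar x)=d$'' for each $k\leq m$ and $d\in D_{m,k}$.

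The \emph{$m$-parents} of $u$ are the values $f_{m,i}(u)$ different from $u$. A \emph{parent} is an $m$-parent for some $m$. A tuple of distinct elements is \emph{$m$-special} if, for one of its entries, all the other entries are $m$-parents of it. Let $\K$ be the class of structures satisfying (K1)--(K4) below.
\begin{itemize}
\item[(K1)] The parent relation has no directed cycles.
\item[(K2)] Every tuple $\bar x$ of $k\leq m$ distinct elements has exactly one \emph{$m$-label} $\ell_m(\bar x)\in D_{m,k}$. Tuples with repetitions have none.
\item[(K3)] There is a random order $\mu$ on the structure such that, for all such $m$ and $\bar x$,
\[
\|\ell_m(\bar x)-\mu_{\bar x}\|\leq\eps_m+\sum\{\eps_j:j\geq m,\ \bar x\text{ is $j$-special}\}.
\]
\end{itemize}
The right side is at most $3\eps_m$. Hence $\mu_{\bar x}=\lim_m\ell_m(\bar x)$, so $\mu$ is unique and is preserved by embeddings. In particular,
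\begin{equation}\label{eq:rho}
\|\ell_{N+1}(\bar x)-\mu_{\bar x}\|\leq\rho_N .
\end{equation}

For the last axiom, fix $N\geq2$, an element $u$, and a tuple $\bar y$ of $k$ distinct elements other than $u$, with $1\leq k\leq N$. A \emph{test} is a pair $(m,\bar x)$, where $m\leq N$ and $\bar x$ is a tuple of between $2$ and $m$ distinct elements of $\{u\}\cup\bar y$ which includes $u$. The \emph{excess} of a random order $\nu$ on $\{u\}\cup\bar y$ at this test is
\[
e_{m,\bar x}(\nu):=\|\ell_m(\bar x)-\nu_{\bar x}\|-\eps_m-\sum\{\eps_j:m\leq j<N,\ \bar x\text{ is $j$-special}\}.
\]
It is convex and $1$-Lipschitz in $\nu$, and is at most $1$. For a random order $\kappa$ on $\{1,\dots,k\}$, let
\[
g_N(u,\bar y;\kappa):=\min_{\nu_{\bar y}=\kappa}\ \max_{(m,\bar x)}\ e_{m,\bar x}(\nu).
\]
By Lemma~\ref{lem:random}(2), this is $1$-Lipschitz in $\kappa$.
\begin{itemize}
\item[(K4)] If all entries of $\bar y$ are $N$-parents of $u$, then
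\begin{equation}\label{eq:K4}
g_N\bigl(u,\bar y;\ell_{N+1}(\bar y)\bigr)\leq\eps_N-\beta_N^k .
\end{equation}
\end{itemize}

Inequality \eqref{eq:K4} depends on finitely many atomic formulas, so (K4) is a set of universal sentences. Condition (K3) passes to substructures. It also passes to ultraproducts, since the series in it converges uniformly. Thus $\K$ is the class of models of a universal theory.

As all functions are unary, a union of substructures is a substructure. Given sets $A$ and $B$, call a tuple from $A\cup B$ \emph{mixed} if it is contained in neither. An $m$-label of $\bar x$ is \emph{$\nu$-accurate} if it is within $\eps_m$ of $\nu_{\bar x}$. Accurate labels can always be chosen.

\begin{lemma}\label{lem:glue}
Let $A,B\in\K$ intersect in a common substructure.
\begin{enumerate}
\item If $\nu$ is a random order on $A\cup B$ extending those of $A$ and $B$, then any choice of $\nu$-accurate labels for the mixed tuples makes $A\cup B$ a member of $\K$.
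\item If $A$ and $B$ are substructures of a member of $\K$, then the labels of mixed tuples are $\mu$-accurate.
\end{enumerate}
In particular, $\K$ has amalgamation and joint embedding.
\end{lemma}

\begin{proof}
Parents of elements of $A$ lie in $A$, and likewise for $B$. So no mixed tuple is special, and every parent cycle or instance of (K4) lies within $A$ or within $B$. This gives (1) and (2). The last statement follows from (1) and Lemma~\ref{lem:random}(1).
\end{proof}

\subsection{Quantifier elimination}
The constants were chosen so that \eqref{eq:K4} spreads from parents to other tuples.

\begin{lemma}\label{lem:spread}
In a member of $\K$, inequality \eqref{eq:K4} holds whenever $u$ is not a parent of any entry of $\bar y$.
\end{lemma}

\begin{proof}
Write $\eps,\beta,\rho$ for $\eps_N,\beta_N,\rho_N$. Let $\bar y_0$ consist of the entries of $\bar y$ which are $N$-parents of $u$, and let $j$ be its length. By (K4) we may assume $j<k$. Call a test \emph{inner} if its tuple lies in $\{u\}\cup\bar y_0$, and \emph{outer} otherwise. The tuple of an outer test is not $N$-special.

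Let $\nu_0$ be the restriction of $\mu$ to $\{u\}\cup\bar y$. By (K3), its excess is at most $\eps+\rho$ at inner tests and at most $\rho$ at outer tests. There is also $\nu_1$ extending $\mu_{\bar y}$ whose excess at inner tests is at most $\eps-\beta^j+\rho$. If $j=0$ there are no inner tests. If $j\geq1$, apply (K4) and \eqref{eq:rho} to $\bar y_0$, and extend the resulting random order by Lemma~\ref{lem:random}(1).

Let $\nu:=(1-2\beta)\nu_0+2\beta\nu_1$, which extends $\mu_{\bar y}$. By convexity, its excess is at most $\eps+\rho-2\beta^{j+1}$ at inner tests and at most $\rho+2\beta$ at outer tests. Both bounds are at most $\eps+\rho-2\beta^k$. By \eqref{eq:rho} and $2\rho=\beta^N\leq\beta^k$,
\[
g_N\bigl(u,\bar y;\ell_{N+1}(\bar y)\bigr)\leq\eps+2\rho-2\beta^k\leq\eps-\beta^k.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:qe}
The existentially closed members of $\K$ are the models of a complete theory $T^*$ with quantifier elimination.
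\end{prop}

\begin{proof}
Fix a quantifier-free formula $\varphi(\bar u,\bar x)$, with $\bar x$ nonempty. The set of quantifier-free types of $\bar x$ which are consistent with $\varphi$ in $\K$ is closed, by compactness. We show that it is open, so that it is defined by a quantifier-free formula $\varphi^*(\bar x)$. By amalgamation, the existentially closed members of $\K$ are then exactly those satisfying all the sentences $\forall\bar x(\varphi^*\leftrightarrow\exists\bar u\,\varphi)$. This gives quantifier elimination, and completeness follows from joint embedding.

So let $B\in\K$ and $B\models\varphi(\bar b,\bar a)$, and let $A:=\gen{\bar a}$ be the generated substructure. We need a quantifier-free formula true of $\bar a$ which, in any member of $\K$, guarantees a solution of $\varphi$ in an extension.

Let $F$ be the finite set of elements of $B\setminus A$ which occur in $\bar b$ or are values of subterms of $\varphi(\bar b,\bar a)$. Discard all other elements of $B\setminus A$, and redefine $f_{m,i}(u):=u$ whenever its value has been discarded. The formula $\varphi(\bar b,\bar a)$ still holds. The result is still in $\K$, since specialness and \eqref{eq:K4} depend only on labels and parent relations among the elements concerned. By (K1), the elements of $F$ can be added to $A$ one at a time so that each stage is a substructure. Working backwards through these stages, it is enough to prove the following.
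\begin{itemize}
\item[$(\dagger)$] Let $A\subseteq B=A\cup\{u\}$ be in $\K$, with $u\notin A$, and let $B\models\varphi(u,\bar a)$, where $\bar a$ is a nonempty tuple from $A$. There are a tuple $\bar y\supseteq\bar a$ from $A$ and a quantifier-free $\chi$ true of $\bar y$ such that, whenever $A'\in\K$ and $A'\models\chi(\bar y')$, some extension of $A'$ in $\K$ contains a solution of $\varphi(u',\bar a')$. Here $\bar a'$ is the part of $\bar y'$ corresponding to $\bar a$.
\end{itemize}

Let $\bar y$ list, without repetitions, the entries of $\bar a$ and the values in $A$ of subterms of $\varphi(u,\bar a)$. Let $k$ be its length. Choose $N\geq2$ greater than $k$ and than the levels of all symbols in $\varphi$. Let $\chi$ say that the entries of $\bar y$ are distinct, and record all labels and all equations $f_{m,i}(y)=y^*$ among them, for $m\leq N+1$.

Given $A'$ and $\bar y'$, add a new element $u'$ to $A'$ as follows.
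\begin{itemize}
\item For $m<N$, let $f_{m,i}(u')$ be the entry of $\bar y'$ corresponding to $f_{m,i}(u)$ if the latter is in $\bar y$, and let it be $u'$ otherwise.
\item Let the $N$-parents of $u'$ be exactly the entries of $\bar y'$. Give $u'$ no parents of higher level.
\item On tuples from $\{u'\}\cup\bar y'$ containing $u'$, copy the labels of level at most $N$ from $B$.
\end{itemize}
Then (K1) holds. For $m\leq N$, the truth of \eqref{eq:K4} at level $m$ is the same for $u'$ and a subtuple of $\bar y'$ as for $u$ and the corresponding subtuple of $\bar y$. So (K4) holds for $u'$: at levels below $N$ by (K4) in $B$, and at level $N$ by Lemma~\ref{lem:spread}, as $u$ is not a parent of any element of $A$.

Let $\mu'$ be the random order of $A'$. By \eqref{eq:K4} for $u',\bar y'$ and \eqref{eq:rho} in $A'$,
\[
g_N(u',\bar y';\mu'_{\bar y'})\leq\eps_N-\beta_N^k+\rho_N\leq\eps_N .
\]
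So some random order on $\{u'\}\cup\bar y'$ extends $\mu'_{\bar y'}$ and has excess at most $\eps_N$ at every test. Amalgamate it with $\mu'$ to get $\nu$ on $A'\cup\{u'\}$. The copied labels satisfy (K3) for $\nu$, because their tuples are now $N$-special. Choose all remaining labels $\nu$-accurately. The resulting structure is in $\K$. It satisfies $\varphi(u',\bar a')$, since all symbols of $\varphi$ have level below $N$.
\end{proof}

\subsection{The properties of $T^*$}
Let $\mathbb M$ be a monster model of $T^*$, with random order $\mu$. By quantifier elimination, every small member of $\K$ extending a substructure $B$ of $\mathbb M$ embeds in $\mathbb M$ over $B$.

If $(b_i)$ is an infinite indiscernible sequence, then $\gen{b_i}\cap\gen{b_j}$ does not depend on $i\neq j$. It consists of the values of the terms which are constant along the sequence, and we call it the \emph{root}. If $(b_i)$ is indiscernible over $a$, then $\gen a\cap\gen{b_i}$ is contained in the root.

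\begin{proof}[Proof of Theorem~\ref{thm:example}]
We show that $T^*$ has the three required properties.

\medskip
\noindent\emph{Step 1: $T^*$ has $\SOP_n$ for every $n\geq3$.}
Choose $m$ with $4n\eps_m<1$. Let $R(x,y)$ say that $x\neq y$ and that $\ell_m(x,y)$ gives the event $x<y$ probability at least $1-\eps_m$. The set $\omega$, with no parents, its usual order (with probability $1$) and accurate labels, is in $\K$ and is an $R$-chain. By (K3), $R(x,y)$ implies $\mu(x<y)\geq1-4\eps_m$. An $n$-cycle for $R$ would therefore give positive probability to a cycle in a linear order.

\medskip
\noindent\emph{Step 2: $T^*$ is $\NSOP$.}
Suppose that a quantifier-free $\varphi(x;y)$ has $\SOP$. By Ramsey's theorem and compactness, there are an indiscernible sequence $(b_i)_{i\in\mathbb Z\setminus\{0\}}$ with $\varphi(\mathbb M;b_i)$ increasing, and a tuple $a$ such that $\varphi(a;b_i)$ holds exactly for $i>0$ and each half of the sequence is indiscernible over $a$. Let $C$ be the root, and put $A:=\gen a\cup C$ and $B_i:=\gen{b_i}$. Then $A\cap B_i=C$ for all $i$.

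Let $B:=B_1\cup B_2$, and let $\nu_1$ be the restriction of $\mu$ to $A\cup B$. Let $\nu_0$ be the random order on $A\cup B$ obtained by transporting $\mu$ from $A\cup B_{-2}\cup B_{-1}$, along the bijection which fixes $A$ and sends $b_{-2}b_{-1}$ to $b_1b_2$. For $\lambda\in[0,1]$, put $\nu_\lambda:=(1-\lambda)\nu_0+\lambda\nu_1$. Each $\nu_\lambda$ agrees with $\mu$ on $A$ and on $B$, and is preserved by the natural bijection $A\cup B_1\to A\cup B_2$.

Keep the structures $A$ and $B$, and consider relabelling the mixed tuples. The truth of $\varphi(a;b_1)$ depends on finitely many labels of mixed tuples in $A\cup B_1$. Let $\Lambda^+$ be the set of $\lambda$ for which some $\nu_\lambda$-accurate choice of these labels makes it true, and $\Lambda^-$ the set for which some such choice makes it false. These sets are closed and cover $[0,1]$. By Lemma~\ref{lem:glue}(2), $1\in\Lambda^+$ and $0\in\Lambda^-$. As $[0,1]$ is connected, some $\lambda$ lies in both.

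For this $\lambda$, label $A\cup B_1$ so that $\varphi(a;b_1)$ holds, and $A\cup B_2$ so that $\varphi(a;b_2)$ fails. No mixed tuple lies in both sets, so the choices do not conflict. Complete them to a $\nu_\lambda$-accurate labelling. By Lemma~\ref{lem:glue}(1), $\varphi(x;b_1)\wedge\neg\varphi(x;b_2)$ has a solution in $\mathbb M$, a contradiction.

\medskip
\noindent\emph{Step 3: $T^*$ is $\NTP_2$.}
Suppose that a quantifier-free $\varphi(x;y)$ has $\TP_2$. By Ramsey's theorem and compactness, we may take a witnessing array $(b_{i,j})_{i<\omega_1,j<\omega}$ in which each row is indiscernible over the others. Let $a$ satisfy $\varphi(a;b_{i,0})$ for all $i$.

We claim that, for all but countably many $i$ and all tuples of terms $\bar s,\bar t$, the order types of $(\bar s(a),\bar t(b_{i,0}))$ and $(\bar s(a),\bar t(b_{i,1}))$ have the same distribution under $\mu$. This is an instance of the preservation of NIP under randomization \cite{BY}; we give the argument. If the claim fails, there are $\bar s,\bar t$, a quantifier-free order formula $E$ and rationals $r<r'$ such that, for infinitely many $i$,
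\[
\mu\bigl(E(\bar s(a),\bar t(b_{i,0}))\bigr)<r<r'<\mu\bigl(E(\bar s(a),\bar t(b_{i,1}))\bigr).
\]
Take $n$ of these rows, renumber them $1,\dots,n$, and put $\bar c_i:=\bar t(b_{i,0})$. All paths through the array have the same type. So for each $\sigma\in\{\pm1\}^n$ there is $\bar a_\sigma$ such that $\mu(E(\bar a_\sigma,\bar c_i))$ is above $r'$ if $\sigma_i=1$ and below $r$ if $\sigma_i=-1$. Averaging over $\sigma$,
\begin{equation}\label{eq:average}
\mathbb E_\sigma\sum_{i\leq n}\sigma_i\,\mu\bigl(E(\bar a_\sigma,\bar c_i)\bigr)\geq n(r'-r)/2 .
\end{equation}
Now fix a linear order on all the elements involved. The vector of truth values $(E(\bar a_\sigma,\bar c_i))_{i\leq n}\in\{0,1\}^n$ is determined by the order type of $\bar a_\sigma$ over $\bar c_1\dots\bar c_n$. As $\sigma$ varies it thus takes at most $p(n)$ values, for a polynomial $p$ depending only on the lengths of $\bar s$ and $\bar t$. Every nonempty $V\subseteq\{0,1\}^n$ satisfies $\mathbb E_\sigma\max_{v\in V}\sum_i\sigma_iv_i\leq\sqrt{2n\log|V|}$, by Massart's finite class lemma \cite{Mas}. Averaging over the random order, the left side of \eqref{eq:average} is at most $\sqrt{2n\log p(n)}$. This is impossible for large $n$, which proves the claim.

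Let $B_{i,j}:=\gen{b_{i,j}}$, and let $C_i$ be the root of row $i$. The sets $(B_{i,0}\cup B_{i,1})\setminus C_i$ are pairwise disjoint, and $\gen a$ is countable. So we can choose $i$ as in the claim such that this set misses $\gen a$. Put $A:=\gen a\cup C_i$ and $B:=B_{i,0}\cup B_{i,1}$. The natural bijection $A\cup B_{i,0}\to A\cup B_{i,1}$ preserves $\mu$. Relabel the mixed tuples of $A\cup B_{i,1}$ by copying the labels from $A\cup B_{i,0}$. By Lemma~\ref{lem:glue}, the new structure on $A\cup B$ is in $\K$. It satisfies $\varphi(a;b_{i,0})\wedge\varphi(a;b_{i,1})$ and embeds in $\mathbb M$ over $B$. This contradicts the inconsistency of row $i$.
\end{proof}

\end{document}
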